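# Smooth nonnegative data do not give C^{1,1} solutions of the Monge–Ampère equation in dimensions n ≥ 4

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dimensions 2 and 3, Guan and Guan–Li proved that smooth nonnegative data give $C^{1,1}$ solutions of the degenerate Monge–Ampère equation. We show that this fails in every dimension $n\ge4$, even for polynomial data with isolated zeros. The failure occurs in the Dirichlet problem on the ball, in the Minkowski problem and in Aleksandrov's problem. For the Minkowski problem with smooth nonnegative data, we also show that the optimal Hölder exponent of the gradient of the support function has order exactly $1/\log n$.

## 1. Introduction

### The problem and previous results

Does $0\le f\in C^\infty$ imply $C^{1,1}$ regularity in the classical global problems for $\det D^2u=f$? The best previous results are as follows.

* For the Dirichlet problem on a smooth uniformly convex domain, $u\in C^{1,1}$ if $f^{1/(n-1)}\in C^{1,1}$. This is due to Guan [G] for zero boundary values and to Guan–Trudinger–Wang [GTW] in general. Lyu [L] recently obtained the same conclusion when $f^{3/(2n-2)}\in C^{2,1}$ on a larger domain.
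* For $n=2,3$, smoothness of $f\ge0$ is enough. Guan [G] proved this for zero boundary values, and Guan–Li [GL] proved it for Aleksandrov's problem on $S^n$. For $n\ge4$ these papers, and later work such as [CTWX], need extra hypotheses on $f$.
* Wang [W] showed that $C^{1,1}$ regularity fails for $f=|x'|^N\eta(x_n/|x'|^l)$ when $\eta$ is a compactly supported bump and $N<2(n-1)(l-1)$. Complex and Hessian versions appear in [P, DPZ]. Wang's density has only finitely many derivatives.

Guan, Trudinger and Wang pointed out that for geometric applications one wants to assume nothing about $f\ge 0$ except smoothness; see also [L, Remark 1.5]. To my knowledge it has remained open whether this is possible for $n\ge4$. We show that it is not.

### New results

Write $x=(y,z)\in\mathbb R\times\mathbb R^{n-1}$ and $r=|z|$. A function of $x$ is also regarded as a function on $S^n=\{(x,x_{n+1}):|x|^2+x_{n+1}^2=1\}$. We call $(0,1)\in S^n$ the pole.

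**Theorem 1.** Let $n\ge4$. Take a sufficiently large integer $l$ and then a sufficiently large $\lambda$. Put $N=2(n-1)(l-1)-2$, $\gamma=1-\frac2{nl}$ and
$$f_\lambda=r^N-(y/\lambda)^2r^{N-2l}+(y/\lambda)^4r^{N-4l}+(y/\lambda)^{2n}.$$
This is a polynomial, and it is positive for $x\neq0$. For every $\beta\in(\gamma,1]$:

(a) The convex solution of $\det D^2u=f_\lambda$ in the unit ball with zero boundary values is not $C^{1,\beta}$ in any neighbourhood of $0$.

(b) The support function of the convex body with surface area measure $f_\lambda\,dX$ on $S^n$ is not $C^{1,\beta}$ in any neighbourhood of the pole.

(c) The convex body whose integral Gauss curvature is a constant multiple of $f_\lambda\,dX$ does not have a $C^{1,\beta}$ boundary.

By [G, GL], the restriction $n\ge4$ is sharp. The next theorem measures how much regularity survives.

**Theorem 2.** There are absolute constants $c,C>0$ with the following properties.

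(i) For every $n\ge4$ there is a nonnegative polynomial, vanishing only at $x=0$, for which (a)–(c) hold with some $\gamma<1$ satisfying $\gamma\le C/\log n$.

(ii) Let $n\ge2$. If a convex body in $\mathbb R^{n+1}$ has surface area measure $f\,dX$ with $0\le f\in C^\infty(S^n)$, then its support function is in $C^{1,c/\log n}(S^n)$. In particular, the body is strictly convex.

Part (ii) is proved only for the Minkowski problem, and we do not determine the exact exponent in a given dimension.

**Corollary 3.** Let $n\ge4$.

(i) For every bounded smooth uniformly convex domain and all smooth boundary values, there is a smooth $f\ge0$ with exactly one zero such that the solution of $\det D^2u=f$ is not locally $C^{1,1}$.

(ii) There is a smooth $f\ge0$ on $\mathbb{CP}^n$ such that the continuous $\omega_{FS}$-plurisubharmonic solution of $(\omega_{FS}+dd^c\varphi)^n=f\omega_{FS}^n$ has unbounded Laplacian.

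### Method

The construction resembles the strategy that Kim, Lee and Rhee [KLR], after Daskalopoulos–Hamilton [DH] and Daskalopoulos–Lee [DL], use for flat sides of Gauss curvature flows. They find the singular exponent by balancing terms, turn the interface into a fixed boundary by a hodograph transformation, and use a self-similar supersolution to show that the degeneracy persists in time.

Here persistence through scales replaces persistence in time. Our hodograph transformation is the classical partial Legendre transform. In the new variables the cumulative Monge–Ampère mass solves a scalar equation in a quadrant with zero data on both axes, so a self-similar supersolution controls it down to the origin. The form of the density is Wang's, but the profile is now a positive polynomial.

Theorem 2(ii) uses a separate argument: a multi-point maximum principle, in the tradition of Korevaar and Andrews, weighted by a harmonic measure.

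### Standard facts

**Dirichlet problem.** On a ball, Aleksandrov solutions exist, are unique, obey the comparison principle and are stable under uniform convergence of $f$. They are smooth when the data are smooth and $f>0$ [CNS, F].

**Minkowski problem.** A continuous $f\ge0$ with $f\not\equiv0$ and $\int Xf\,dX=0$ is the surface area density of a convex body, unique up to translation. With its centroid at $0$, the body depends continuously on $f$ [S]. If $f$ is smooth and positive, the 1-homogeneous support function $H$ is smooth away from $0$ [CY]. Its equation can be written as
$$\det\big(D^2H(w)[v_i,v_j]\big)_{i,j=1}^n=\tilde f(w)\det(w,v_1,\dots,v_n)^2,\qquad \tilde f(w)=|w|^{-n-2}f(w/|w|).\tag{1}$$

**Aleksandrov's problem.** The integral Gauss curvature of a body containing $0$ in its interior assigns to $E\subset S^n$ the measure of the set of unit normals at boundary points with direction in $E$. It is weakly continuous under Hausdorff convergence [S]. An even, almost everywhere positive density $f$ of total mass $|S^n|$ satisfies Aleksandrov's condition. It is therefore the integral curvature of a body that is unique up to dilation [A]. If $f$ is smooth and positive, the gauge $U$ of the body is smooth away from $0$ [O]. It satisfies (1) with $f$ replaced on $S^n$ by $f|DU|^{n+1}/U$.

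## 2. A self-similar barrier

Put $m=n-1$. Let $P$ be an even polynomial of degree $k$ that is positive on $\mathbb R$. Let $l$ be a positive integer and $N\ge kl$ a positive even integer. Define the polynomials
$$f(y,z)=r^NP(y/r^l),\qquad f_\lambda(y,z)=f(y/\lambda,z)+(y/\lambda)^{2n}.$$
The equation $\det D^2u=f$ is invariant under $u\mapsto t^{-(a+l)}u(t^ly,tz)$, where
$$a=\frac{N+2m+2l}{n}-l.$$
We assume $1\le a<l$, which implies $N/l<2n-2$. Set
$$\gamma=\frac al,\qquad b=a+l-1,\qquad D=N+m+l=mb+a,\qquad M=\frac Da,$$
$$F(y)=\int_0^yP,\qquad \mathcal F(y,r)=r^{m-1}\int_0^yf(y',r)\,dy'=r^{D-1}F(y/r^l).$$

**Definition.** The triple $(P,l,N)$ is *admissible* if there are $L>0$ and $\psi\in C^\infty[0,1]$, with $\psi(0)>0$, $\psi'>0$ and $\psi''\le0$, such that the function
$$Y(s)=\begin{cases}F^{-1}\big(M\psi(s)-s\psi'(s)\big),&0\le s\le1,\\ s^{1/\gamma}\big(Y(1)+Ll(1-s^{-1/a})\big),&s\ge1,\end{cases}$$
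satisfies
$$Y-\gamma sY'+\frac{\gamma L}{4m}\frac{\psi''}{\psi'}<0\quad\text{on }[0,1],\tag{A1}$$
$$\Theta:=\psi(1)-\int_1^\infty F(Y(s))s^{-M-1}\,ds>0.\tag{A2}$$

The function $Y$ is positive and strictly increasing. The integral converges because $(k+1)/\gamma<M$. Integration by parts gives
$$M\Theta=\psi'(1)-\int_1^\infty P(Y)Y's^{-M}\,ds.\tag{2}$$

We fix an admissible triple in Sections 2 and 3. Examples are constructed in Section 4.

**Lemma 4.** There are continuous functions $\Phi,\bar y,\bar q$ on the quadrant $\{p\ge0,\ r\ge0\}$ with the following properties.

* They are positive except at the origin.
* They are homogeneous of degrees $D,l,b$ under $(p,r)\mapsto(t^ap,tr)$.
* Away from the origin they are smooth up to the boundary on each side of a curve $p=\Lambda r^a$, and $\Phi$ is $C^1$.
* For some $c>0$, on each side of this curve,
$$\Phi_r=\mathcal F(\bar y,r),\qquad \Phi_p=\frac{\bar q^m}m,\qquad \bar y_r+\bar q_p\le-c\,(r+p^{1/a})^{l-1}.$$

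*Proof.* Extend $\psi$ to $s\ge1$ by
$$\psi(s)=s^M\Big(\Theta+\int_s^\infty F(Y(t))t^{-M-1}dt\Big).$$
Then $\psi\in C^1[0,\infty)$ and $M\psi-s\psi'=F(Y)$ everywhere. For $s\ge1$,
$$s^{1-M}\psi'(s)=M\Theta+\int_s^\infty P(Y)Y't^{-M}dt,$$
which is positive and decreasing. Put $Q=(\psi')^{1/m}$. Since $(M-1)/m=b/a\le2/\gamma$, for $s>1$ we have
$$Q'(s)\le\frac2\gamma Q(1)s^{(l-1)/a},\qquad Y-\gamma sY'=-Ls^{(l-1)/a}.$$
With $\kappa=\gamma L/(4Q(1))$ it follows that
$$Y-\gamma sY'+\kappa Q'\le-\tfrac L2s^{(l-1)/a}\qquad(s>1).\tag{3}$$
On $[0,1]$ we have $Q\ge Q(1)$ and $Q'=Q\psi''/(m\psi')\le0$. So (A1) gives
$$Y-\gamma sY'+\kappa Q'\le-c\qquad(0\le s\le1).\tag{4}$$

For $r>0$ let $s=p/(\Lambda r^a)$ and define
$$\Phi=\frac{r^D}a\psi(s),\qquad \bar y=r^lY(s),\qquad \bar q=\Big(\frac m{a\Lambda}\Big)^{1/m}r^bQ(s).$$
The formulas for $\Phi_r$ and $\Phi_p$ follow by differentiation. Choose $\Lambda$ so that $(l\Lambda)^{-1}(m/(a\Lambda))^{1/m}=\kappa$. Then
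$$\bar y_r+\bar q_p=l\,r^{l-1}(Y-\gamma sY'+\kappa Q'),$$
and (3), (4) give the required inequality.

It remains to check the axis $r=0$. Put $\rho=(p/\Lambda)^{1/a}$. For $r\le\rho$,
$$\bar y=(Y(1)+Ll)\rho^l-Ll\rho^{l-1}r,\qquad \Phi=\frac\Theta a\rho^D+\int_0^r\mathcal F(\bar y(p,t),t)\,dt.$$
These are polynomials in $(\rho,r)$, and $\bar y,\Phi,\Phi_p$ are positive when $r=0<p$. ∎

## 3. A criterion for singularity

Call a function *symmetric* if it depends only on $|y|$ and $r$. Put
$$R_t=[0,t^a]\times[0,t],\qquad \Gamma_t=\{(p,r)\in R_t:\ p=t^a\text{ or }r=t\}.$$

Let $u$ be smooth and symmetric, with $D^2u>0$, near the cylinder $\{|y|\le y_*,\ r\le t\}$. Assume
$$u_y(y_*,r)\ge t^a\quad\text{for }r\le t.\tag{5}$$
On $R_t$ define $y(p,r)\in[0,y_*]$ by $u_y(y,r)=p$, and put $q(p,r)=u_r(y(p,r),r)\ge0$. Then
$$y_p=\frac1{u_{yy}},\qquad y_r=-\frac{u_{yr}}{u_{yy}}=-q_p,\qquad q_r=u_{rr}-\frac{u_{yr}^2}{u_{yy}}.$$
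The density $g=\det D^2u$ equals $u_{yy}q_r(q/r)^{m-1}$. Hence $q^{m-1}q_r=r^{m-1}g\,y_p$. Define
$$\mathcal G(y,r)=r^{m-1}\int_0^yg(y',r)\,dy',\qquad \Psi(p,r)=\int_0^r\mathcal G(y(p,r'),r')\,dr'.$$
Since $q(p,0)=0$, we obtain
$$\Psi_r=\mathcal G(y,r),\qquad \Psi_p=\frac{q^m}m,\qquad y_r+q_p=0.\tag{6}$$
The function $\Psi$ is nondecreasing in each variable and vanishes on both axes.

**Lemma 5.** There are $\varepsilon_0,C_1>0$, depending only on the barrier, such that the following holds. Let $u$ be as above, and suppose that
$$g\ge f/2\quad\text{and}\quad|g-f|\le\varepsilon_0t^N\qquad\text{on }\{|y|\le\min(y_*,C_1t^l),\ r\le t\}.\tag{7}$$
If $\Psi\le\Phi$ on $\Gamma_t$, then

(i) $\Psi\le\Phi$ on $\Gamma_{t/2}$;

(ii) $y(t^a,r)\le C_1t^l$ for some $r\in[0,t]$.

*Proof.* The scaling $u\mapsto t^{-(a+l)}u(t^ly,tz)$ replaces $\Psi$ by $t^{-D}\Psi(t^ap,tr)$. So we may assume $t=1$.

We first lower the barrier near $\Gamma_{1/2}$. Let $\omega$ be smooth, equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Put
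$$\chi=\omega(p^{1/a})\omega(r)-\omega(4p^{1/a})\omega(4r).$$
Then $\chi$ is smooth, $\chi=1$ on $\Gamma_{1/2}$, $\chi=0$ on $R_{1/8}\cup\Gamma_1$, and $\chi_r=0$ for $r\le\frac18$.

Let $\tilde\Phi=\Phi-\tau\chi$. Define $\tilde y,\tilde q$ by $\mathcal F(\tilde y,r)=\tilde\Phi_r$ and $\tilde q=(m\tilde\Phi_p)^{1/m}$, with $\tilde y=\bar y$ for $r\le\frac18$. Let $K$ be the closure of $R_1\setminus R_{1/8}$. As $\tau\to0$, we have $(\tilde y,\tilde q)\to(\bar y,\bar q)$ in $C^1$ on each of the two smooth pieces of $K$. We can therefore fix $\tau,c_0>0$ so that $\tilde\Phi,\tilde y,\tilde q\ge0$ and
$$\tilde y_r+\tilde q_p\le-c_0\mathbf 1_K\quad\text{a.e. in }R_1.$$

Since $P(s)$ is comparable to $(1+|s|)^k$, there is $C\ge1$ with $F(Cs)\ge2F(s)$ for all $s\ge0$. So we can choose $C_1\ge\max_{R_1}\tilde y$ with
$$\mathcal F(C_1,r)\ge2\mathcal F(\tilde y,r)\ \text{ on }R_1,\qquad \int_0^1\mathcal F(C_1,r)\,dr>2\Phi(1,1).\tag{8}$$
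If (ii) failed, then $g\ge f/2$ and (8) would give $\Psi(1,1)>\Phi(1,1)$. This proves (ii).

For (i), let $\phi=(\Psi-\tilde\Phi-\tau/2)_+$. This function is Lipschitz and vanishes near $\partial R_1$. By (6) and integration by parts,
$$\int_{R_1}\big[(y-\tilde y)\phi_r+(q-\tilde q)\phi_p\big]=\int_{R_1}(\tilde y_r+\tilde q_p)\phi\le-c_0\int_K\phi.$$
On $\{\phi>0\}$ we have $(q-\tilde q)\phi_p=(q-\tilde q)(q^m-\tilde q^m)/m\ge0$ and
$$(y-\tilde y)\phi_r=(y-\tilde y)\big(\mathcal G(y,r)-\mathcal F(\tilde y,r)\big).$$
If $y>C_1$, both factors are nonnegative by (7) and (8). If $y\le C_1$, monotonicity of $\mathcal F$ shows that the product is at least
$$(y-\tilde y)\big(\mathcal G(y,r)-\mathcal F(y,r)\big)\ge-C_1^2\varepsilon_0.$$
Hence $c_0\int_K\phi\le C_1^2\varepsilon_0$.

Choose $\sigma\in(0,\frac12]$ so that $\tilde\Phi$ oscillates by at most $\tau/4$ on squares of side $\sigma$ in $R_1$. Suppose that $\Psi>\Phi=\tilde\Phi+\tau$ at some $X\in\Gamma_{1/2}$. Since $\Psi$ is nondecreasing, $\phi\ge\tau/4$ on $X+[0,\sigma]^2\subset K$. This is impossible if $C_1^2\varepsilon_0<c_0\sigma^2\tau/4$. ∎

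**Proposition 6.** There is $\varepsilon>0$ such that for all $A,d_1,d_2,c_1>0$ there is $\lambda_0$ with the following property. Let $\lambda\ge\lambda_0$. For small $\delta>0$, let $u_\delta$ be smooth and symmetric, with $D^2u_\delta>0$, near $\{|y|\le d_1,\ r\le d_2\}$. Assume that on this cylinder
$$\partial_yu_\delta(d_1,z)\ge c_1,\tag{9}$$
$$(1-\varepsilon)A(f_\lambda+\delta)\le\det D^2u_\delta\le(1+\varepsilon)A(f_\lambda+\delta),\tag{10}$$
and that $u_\delta\to u$ uniformly as $\delta\to0$. Then for every $\beta\in(\gamma,1]$, the function $u$ is not $C^{1,\beta}$ in any neighbourhood of $0$.

*Proof.* We apply Lemma 5 to $v_\delta(y,z)=A^{-1/n}\lambda^{-2/n}u_\delta(\lambda y,z)$, with $y_*=d_1/\lambda\le1$. We have
$$\partial_yv_\delta(y_*,z)\ge A^{-1/n}\lambda^{1-2/n}c_1.$$
So (5) holds for all $t\le d_2$ once $\lambda$ is large.

Take $\varepsilon\le\frac12$. The density $g=\det D^2v_\delta$ lies between $(1\pm\varepsilon)(f+y^{2n}+\delta)$, so $g\ge f/2$. On the set in (7) we have $f\le Ct^N$ and $y^{2n}\le y_*^2|y|^{N/l}\le Cy_*^2t^N$. Thus
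$$|g-f|\le C(\varepsilon+y_*^2)t^N+2\delta,$$
where $C$ depends only on the triple and $C_1$. Fix $\varepsilon$ with $C\varepsilon\le\varepsilon_0/4$. For large $\lambda$, (7) then holds whenever $t\le d_2$ and $4\delta\le\varepsilon_0t^N$.

For $\delta\le1$ we also have $\Psi\le C(d_2)y_*$ on $R_{d_2}$, while $\Phi$ has a positive minimum on $\Gamma_{d_2}$. So $\Psi\le\Phi$ on $\Gamma_{d_2}$ for large $\lambda$.

Let $t_j=2^{-j}d_2$ and $h_j=2C_1t_j^l$. Fix $j$ with $h_j\le y_*$. For all small $\delta$, iterating Lemma 5 gives $r\le t_j$ with $\partial_yv_\delta(h_j/2,r)\ge t_j^a$. By convexity and evenness in $y$,
$$v_\delta(h_j,r)+v_\delta(-h_j,r)-2v_\delta(0,r)\ge h_jt_j^a=(2C_1)^{-\gamma}h_j^{1+\gamma}.$$
Letting $\delta\to0$, the limit function satisfies the same inequality for some $r\le t_j$. Now let $j\to\infty$. ∎

## 4. Admissible polynomials

**Lemma 7.** Let $n\ge4$, $P=1-y^2+y^4$ and $N=2m(l-1)-2$. For all large $l$, the triple $(P,l,N)$ is admissible and $\gamma=1-\frac2{nl}$.

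*Proof.* Here $a=l-2/n$. Since $m\ge3$, we have $N\ge4l$ for large $l$. As $l\to\infty$,
$$\gamma\to1,\qquad M\to M_0:=2m+1\ge7,\qquad l(1-s^{-1/a})\to\log s.$$
We first satisfy (A1) and (A2) for these limiting parameters.

For small $\vartheta>0$ put
$$\psi_0(s)=\frac{\vartheta s}{M_0-1}-\frac{\vartheta^3s^3}{3(M_0-3)}+\frac{\vartheta^5s^5}{5(M_0-5)}+\vartheta^4s^{M_0}.$$
Then $M_0\psi_0-s\psi_0'=F(\vartheta s)$ and $\psi_0''=-2\vartheta^3s/(M_0-3)+O(\vartheta^4s)$. Fix $\vartheta$ so that $\psi_0'>0$ and $\psi_0''\le-cs$ on $[0,1]$, with $c>0$.

Because $M_0>5$,
$$\psi_0(1)-\int_1^\infty F(\vartheta s)s^{-M_0-1}ds=\vartheta^4>0.$$
By dominated convergence we can fix $L>0$ such that
$$\psi_0(1)>\int_1^\infty F\big(s(\vartheta+L\log s)\big)s^{-M_0-1}ds.\tag{11}$$

Now put $\psi=\psi_0+\eta^2-\eta s^2$, with $\eta>0$ small. Then $\psi(0)>0$, $\psi'>0$ and $\psi''/\psi'\le-c(s+\eta)$, with $c$ independent of $\eta$. On $[0,1]$ the limiting profile is
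$$Y=F^{-1}\big(F(\vartheta s)+M_0\eta^2-(M_0-2)\eta s^2\big).$$
Since $F^{-1}$ is smooth,
$$|Y-sY'|\le C(\eta^2+\eta s^2)\le C\eta(s+\eta).$$
So the limiting form of (A1) holds strictly on $[0,1]$ for small $\eta$. As $\eta\to0$ we have $Y(1)\to\vartheta$ and $\psi(1)\to\psi_0(1)$. So (11) gives the limiting form of (A2). Fix such an $\eta$.

Keep $\psi$ and $L$ fixed and let $l\to\infty$. The profiles $Y$ converge in $C^1[0,1]$. On $[1,\infty)$ they converge pointwise and are bounded by $Cs^{11/10}$ for large $l$. The integrands in (A2) are then bounded by $Cs^{-3/2}$. Both strict inequalities therefore persist for large $l$. ∎

To make $\gamma$ small we need a polynomial that drops sharply and then grows slowly. The degree bound below reflects the logarithmic rate of polynomial approximation with weight $e^{-|y|}$, known from [FGR]. We give a direct proof, using the generating function of the Mittag-Leffler polynomials.

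**Lemma 8.** For $0<\epsilon\le1$ there is a positive even polynomial $W$ of degree at most $e^{70/\epsilon}$ such that
$$W\ge1\text{ on }[0,\tfrac1{10}],\qquad W(y)\le e^{-1+\epsilon|y|}\text{ for }|y|\ge1,\qquad W(y)\le e^{2+\epsilon|y|}\text{ on }\mathbb R.$$

*Proof.* For real $y$ and complex $|t|<1$, expand
$$\Big(\frac{1+t}{1-t}\Big)^{i\epsilon y/\pi}=\sum_{j\ge0}g_j(y)t^j.$$
Each $g_j$ is a polynomial of degree at most $j$. The left side has modulus at most $e^{\epsilon|y|/2}$. Cauchy's estimate gives $|g_j(y)|\le e^{\epsilon|y|/2}$.

For $|\xi|\le10$ take $t=\tanh(\pi\xi/(2\epsilon))$. The left side becomes $e^{i\xi y}$, and $1-|t|\ge\vartheta:=e^{-10\pi/\epsilon}$. Truncate the series at $d=\lceil10\vartheta^{-2}\rceil$, so that
$$\sum_{j>d}|t|^j\le e^{-\vartheta d}/\vartheta\le\tfrac1{10}.$$
Average over $\xi\in[-10,10]$ and take the real even part. This gives an even real polynomial $S$ of degree at most $d$ with
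$$\Big|S(y)-\frac{\sin10y}{10y}\Big|\le\frac1{10}e^{\epsilon|y|/2}.$$
Thus $S\ge0.7$ on $[0,\frac1{10}]$, $|S|\le0.2e^{\epsilon|y|/2}$ for $|y|\ge1$, and $|S|\le1.1e^{\epsilon|y|/2}$ everywhere. Take $W=4S^2+\frac1{10}$. ∎

**Lemma 9.** For all large $n$ there is an admissible triple with $\gamma\le C/\log n$.

*Proof.* Let $C_0=2\cdot70\cdot512$ and $l=n$. Increasing $N$ by $2$ increases $\gamma$ by $2/n^2$. So we can choose an even $N$ with
$$C_0/\log n\le\gamma\le2C_0/\log n.$$
For large $n$ we then have $2\le a<l$, $N\ge l(n-4)$, $\gamma M\ge m$ and $M\le n^2$.

Apply Lemma 8 with $\epsilon=\gamma/512$, so that $\deg W\le\sqrt n$. Put
$$B=\lceil\log n\rceil,\qquad P=W^{8B},\qquad L=\frac{8m}{\gamma B}.$$
For large $n$ we have $k\le m/16$, hence $kl\le N$, and $1\le L\le n$.

Let $\psi(s)=A_0-e^{-Bs}/(20M)$, with $A_0$ chosen so that $M\psi(1)-\psi'(1)=F(1)$. Since $F(1)\ge\frac1{10}$, we get $\psi(1)>1/(10M)$ and therefore $\psi(0)>0$. On $[0,1]$ we have $Y\le Y(1)=1$, $Y'>0$ and $\psi''/\psi'=-B$. So the left side of (A1) is at most $1-2<0$.

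We verify (A2) through (2). For large $n$,
$$\psi'(1)=\frac{Be^{-B}}{20M}\ge n^{-4}.$$
For $s\ge1$ put $t=s^{1/\gamma}$. Then $Y\le t(1+L\log t)\le1+L(t^2-1)$ and $s^{-M}\le t^{-m}$. Hence the integral in (2) is at most
$$\int_1^\infty P(y)\,w^{-m/2}\,dy,\qquad w=1+\frac{y-1}L.$$

For $1\le y\le L+1$ we have
$$w^{-m/2}\le e^{-m(y-1)/(4L)}=e^{-\gamma B(y-1)/32},\qquad P(y)\le e^{-8B+\gamma By/64}.$$
This range contributes at most $Le^{-7B}\le n^{-6}$.

On $[-L-1,L+1]$ we have $P\le e^{17B+m/8}$. For $y\ge L+1$, Chebyshev's bound for the growth of a polynomial outside an interval gives
$$P(y)\le e^{17B+m/8}\Big(\frac{2y}{L+1}\Big)^k\le e^{17B+m/8}w^{2k}.$$
This range contributes at most $Le^{17B+m/8}\int_2^\infty w^{-3m/8}dw$. That is exponentially small in $n$, because $3\log2>1$.

The total is less than $n^{-4}$ for large $n$, so $\Theta>0$. ∎

## 5. Proofs of Theorem 1, Theorem 2(i) and Corollary 3

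We prove (a)–(c) for every admissible triple and all large $\lambda$. Theorem 1 then follows from Lemma 7. Theorem 2(i) follows from Lemma 9, with Lemma 7 covering the finitely many remaining dimensions.

**(a) The ball.** Let $u_\delta$ solve $\det D^2u_\delta=f_\lambda+\delta$ with zero boundary values. It is smooth and symmetric, and $u_\delta\to u$ uniformly.

For $\lambda\ge1$ and $\delta\le1$ we have $(\min P)r^N\le f_\lambda+\delta\le C$. Comparison and convexity give
$$-C(1-|x|)\le u_\delta(x)\le-c(1-|x|),$$
with constants independent of $\lambda$ and $\delta$. Choose $d_1<1$ with $C(1-d_1)\le c/4$, and then $d_2\le\frac12$ with $d_1^2+d_2^2<1$. For $r\le d_2$ we get $u_\delta(d_1,z)-u_\delta(0,z)\ge c/4$. By convexity this gives (9), and Proposition 6 applies with $A=1$.

**(b) The Minkowski problem.** Let $H_{\lambda,\delta}$ be the support function of the centred body with surface area density $f_\lambda+\delta$. Put $u_{\lambda,\delta}(x)=H_{\lambda,\delta}(x,1)$. This function is symmetric by uniqueness. By (1),
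$$\det D^2u_{\lambda,\delta}=\theta^{n+2}\big(f_\lambda(\theta x)+\delta\big),\qquad\theta=(1+|x|^2)^{-1/2}.\tag{12}$$
The function $sP'(s)/P(s)$ is bounded. Hence $f_\lambda(\theta x)/f_\lambda(x)\to1$ as $\theta\to1$, uniformly in $x\ne0$ and $\lambda$. So (10) holds with $A=1$ on a neighbourhood of $0$ that does not depend on $\lambda$ or $\delta$.

As $(\lambda,\delta)\to(\infty,0)$, the densities converge uniformly to $P(0)r^N$. This limit is invariant under rotations of the $(y,x_{n+1})$-plane, so the limiting body is too. Thus $u_{\lambda,\delta}\to u_\infty$ locally uniformly, with
$$u_\infty(y,0)=c\sqrt{1+y^2},\qquad c>0.$$
Fix a small $d_1$, and then a small $d_2$ such that $u_\infty(d_1,z)>u_\infty(0,z)$ for $r\le d_2$. Then (9) holds with a fixed $c_1$ for all large $\lambda$ and small $\delta$. Apply Proposition 6.

**(c) Aleksandrov's problem.** Let $U_{\lambda,\delta}$ be the gauge of the solution with density $c_{\lambda,\delta}(f_\lambda+\delta)$, where $c_{\lambda,\delta}$ normalises the total mass. Scale it so that $\max_{S^n}U_{\lambda,\delta}=1$. By uniqueness it has all the symmetries of the density.

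We claim that every subsequential limit $U$ of these gauges is a norm. It is a nonzero seminorm. Suppose $U(e)=0$ for some $e\neq0$. Then the normal maps $DU_{\lambda,\delta}/|DU_{\lambda,\delta}|$ converge almost everywhere to a map into $e^\perp$. This is impossible, because they push uniformly bounded densities forward to the uniform measure on $S^n$.

Weak continuity and uniqueness now give two limits. For fixed $\lambda$, the gauges converge as $\delta\to0$ to the gauge of the body in (c). As $(\lambda,\delta)\to(\infty,0)$, they converge to an $O(2)\times O(m)$-invariant gauge $U_\infty$ whose integral curvature is a multiple of $r^N\,dX$. So (9) follows as in (b).

The function $U_\infty$ is differentiable at the pole. Otherwise, by symmetry, its subdifferential there would be an $m$-dimensional ball in the $z$-directions. Rotating in the $(y,x_{n+1})$-plane would then show that the circle $\{z=0\}$ has positive integral curvature, which is false.

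By convexity, $DU_{\lambda,\delta}$ is therefore as close as we wish to $DU_\infty(0,1)$ on a fixed small neighbourhood of the pole, for all large $\lambda$ and small $\delta$. The equation for $U_{\lambda,\delta}(x,1)$ is (12) with the right side multiplied by
$$c_{\lambda,\delta}\,|DU_{\lambda,\delta}|^{n+1}/U_{\lambda,\delta},\quad\text{evaluated at }\theta\cdot(x,1).$$
So (10) holds for a fixed $A$, and Proposition 6 shows that the gauge is not $C^{1,\beta}$ near the pole. Rays from the origin are transversal to the boundary, so the boundary is not $C^{1,\beta}$. ∎

**Proof of Corollary 3.** We first show that the solution $u$ in (a) is smooth away from $0$, with $D^2u>0$.

Let $\ell$ be a supporting affine function at an interior point, and suppose that $\Sigma=\{u=\ell\}$ has more than one point. By Caffarelli's localisation theorem [C], $\Sigma$ has no extreme point in the open ball at which $f_\lambda>0$. Hence $\Sigma$ contains a boundary point $x_0$.

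Since $\ell\le0$ on the ball, $\ell=c(x\cdot x_0-1)$ with $c>0$. So $x_0$ is unique and $\Sigma=[0,x_0]$. The cone $c(|x|-1)$ then touches $u$ from above at $x_0/2$. Its Hessian is degenerate, which contradicts $f_\lambda(x_0/2)>0$. Thus $u$ is strictly convex, and interior regularity [F] gives the claim.

Now let $V_0$ be smooth near $0$ with $D^2V_0>0$. After subtracting an affine function, assume $V_0(0)=0$ and $DV_0(0)=0$. Choose small $\rho,\eta,\tau>0$ such that $V_0\ge4\eta$ on $\partial B_\rho$ and $\tau|u|<\eta$.

Let $\max_\eta$ be a regularised maximum. That is, it is smooth, convex and nondecreasing, its two partial derivatives sum to $1$, and it equals the maximum when its arguments differ by at least $\eta$. Put
$$V=\max\nolimits_\eta(V_0,\ 2\eta+\tau u)\ \text{ in }B_\rho,\qquad V=V_0\ \text{ elsewhere}.$$
Then $V$ is convex, and it is smooth with $D^2V>0$ away from $0$. Near $0$ it equals $2\eta+\tau u$. So its Monge–Ampère density is smooth and vanishes only at $0$, but $V$ is not $C^{1,1}$ near $0$.

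For (i), apply this at an interior point to a smooth uniformly convex function with the given boundary values.

For (ii), apply it to the Fubini–Study potential $V_0=\log(1+\sum e^{x_i})$, where $x_i=\log|w_i|^2$. The function $\varphi=V-V_0$ is continuous and $\omega_{FS}$-plurisubharmonic. Its Monge–Ampère density is the smooth function $\det D^2V/\det D^2V_0$. If $\Delta\varphi$ were bounded, then $\Delta V$ would be locally bounded, and convexity would make $V$ locally $C^{1,1}$. ∎

## 6. Proof of Theorem 2(ii)

In this section $c,C,c_2,C_2,C_3$ denote positive absolute constants. Let
$$E=\{1<|s|\le n^2\},\qquad d\nu=\frac{ds}{\sqrt{s^2-1}}.$$
Each half of $E$ has $\nu$-mass $T=\operatorname{arcosh}(n^2)\in[1,3\log n]$.

**Lemma 10.** Let $|\xi|\le\frac14$, and let $\mu$ be the probability measure on $E$ proportional to $d\nu/|s-\xi|$. Every polynomial $\Pi$ of degree at most $2n$ with $\Pi(\xi)\ne0$ satisfies
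$$\int\log|\Pi|\,d\mu\ge\log|\Pi(\xi)|-C_3.$$

*Proof.* The harmonic measure at $\xi$ of the plane slit along $\{s\in\mathbb R:|s|\ge1\}$ is
$$d\omega=\frac{\sqrt{1-\xi^2}}{\pi|s-\xi|\sqrt{s^2-1}}\,ds.$$
For $z\in\mathbb C\setminus\{\xi\}$ we have $\int\log\big|\frac{s-z}{\xi-z}\big|\,d\omega\ge0$. To see this, pull back to the unit disc by $s=2\zeta/(1+\zeta^2)$. There $\log|2\zeta-z(1+\zeta^2)|$ is subharmonic, and $\log|1+\zeta^2|$ is the Poisson integral of its boundary values.

If $|z-\xi|<\frac14$, the integrand is nonnegative on $E$. Otherwise
$$\int_E\log\Big|\frac{s-z}{\xi-z}\Big|\,d\omega\ge-\int_{|s|>n^2}\log(1+4|s-\xi|)\,d\omega\ge-\frac{C\log n}{n^2}.$$
Sum over the zeros of $\Pi$ and divide by $\omega(E)\ge c$. ∎

By approximating $f$ with $f+\delta$, it suffices to prove an a priori estimate for smooth positive $f$. The estimate may depend on $n$, $\|f\|_{C^{2n-1}}$ and the Lipschitz constant $\varrho$ of the 1-homogeneous support function $H$. We choose $\gamma$ so that $\gamma T$ is a small absolute constant, fixed at the end of the proof.

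**Step 1: the functional.** Let $x\in\mathbb R^{n+1}\setminus\{0\}$, $|e|=1$, $h>0$ and $|\xi|\le\frac12$. For $s\in E$ write $\sigma=h(s-\xi)$ and $w=x+\sigma e$. Define
$$Z=\int_E\frac{H(w)-H(x)}{|\sigma|}\,d\nu=\int_ES(\sigma)\,d\nu,\qquad S(\sigma)=\frac{H(x+\sigma e)-H(x)-\sigma H_e(x)}{|\sigma|}.$$
The two integrals agree because the halves of $E$ have equal mass. By convexity, $S\ge0$, and $S$ is nondecreasing in $|\sigma|$ on each side of $0$. Also $Z\le4\varrho T$. Put
$$\mathcal M=\sup\ Z\,|x|^\gamma h^{-\gamma}e^{-4\gamma\xi^2}.$$
Taking $\xi=0$ gives
$$H(x+he)+H(x-he)-2H(x)\le\mathcal M|x|^{-\gamma}h^{1+\gamma}.$$
For a convex function this is a $C^{1,\gamma}$ estimate. So it suffices to bound $\mathcal M$.

By homogeneity we may take $|x|=1$. The quantity being maximised tends to $0$ as $h\to0$ or $h\to\infty$, so the supremum is attained. We work at a maximum point and suppose that $\mathcal M\ge1$ is large. Then $h$ is as small as we wish, since $h^\gamma\le4\varrho T/\mathcal M$. In particular we may assume $|\sigma|\le\frac12$ on $E$. Also $Z\ge h^\gamma\ge h$.

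Replacing $(h,\xi)$ by $((1+|\xi|)h,0)$ does not decrease any $|\sigma|$, so it does not decrease $Z$. Maximality gives $e^{4\xi^2}\le1+|\xi|$. Hence $|\xi|\le\frac14$. It follows that
$$c/h\le I:=\int_E\frac{d\nu}{|\sigma|}\le C/h,$$
and the measure of Lemma 10 is $d\mu=d\nu/(I|\sigma|)$.

**Step 2: varying $h$.** Let $Z(t)$ be the value obtained by replacing $h$ with $th$. Then $tZ(t)\le t^{1+\gamma}Z$, with equality at $t=1$. The first and second derivatives at $t=1$ give
$$\int\sigma S'(\sigma)\,d\nu=\gamma Z,\qquad \int|\sigma|H_{ee}(w)\,d\nu\le\gamma(1+\gamma)Z.\tag{13}$$
Since $|\sigma|\,d\nu\ge\frac34\,d\sigma$, the oscillations of $S$ on the two halves of $E$ sum to at most $\frac43\gamma Z$. The two maxima of $S$ sum to at least $Z/T$. If $\gamma T\le\frac38$, the two minima therefore sum to at least $Z/(2T)$. Consequently
$$\int\frac{S(\sigma)}{\sigma^2}\,d\nu\ge\frac{cZ}{Th^2}.\tag{14}$$

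**Step 3: choosing transverse directions.** Define the linear functional
$$\ell(v)=\int\frac{(DH(w)-DH(x))\cdot v}{\sigma|\sigma|}\,d\nu.$$
Convexity and $Z>0$ give $\ell(e)>0$. By homogeneity,
$$(DH(w)-DH(x))\cdot x=H(w)-\sigma H_e(w)-H(x).$$
By convexity this has absolute value at most $|\sigma|\,|H_e(w)-H_e(x)|$. Hence $|\ell(x)|\le\frac12\ell(e)$, and so $\ell(e-(e\cdot x)x)>0$.

It follows that $V=\{v\perp x:\ell(v)=0\}$ has dimension $n-1$, and that $x$, $e$ and $V$ span $\mathbb R^{n+1}$. Take an orthonormal basis $v_1,\dots,v_{n-1}$ of $V$ and put
$$G(w)=\big(D^2H(w)[v_i,v_j]\big),\qquad J=|\det(x,e,v_1,\dots,v_{n-1})|\in(0,1].$$
The number $J$ is unchanged if $x$ is replaced by $w=x+\sigma e$.

**Step 4: the second variation.** For $v\in V$ and $\alpha\in\mathbb R$, replace $x$ by $x+t(v+\alpha e)$ and $\xi$ by $\xi+t\alpha/h$. Then $w$ becomes $w+tv$ and $\sigma$ becomes $\sigma-t\alpha$. Differentiating twice at $t=0$ gives
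$$Z''=\int\frac{H_{vv}(w)}{|\sigma|}\,d\nu-I\,D^2H(x)[v+\alpha e,v+\alpha e]+2\alpha\ell(v)+2\alpha^2\int\frac{S(\sigma)}{\sigma^2}\,d\nu.$$
By maximality, the varied value of $Z$ is at most
$$Z\,e^{4\gamma[(\xi+t\alpha/h)^2-\xi^2]}\,|x+t(v+\alpha e)|^{-\gamma},$$
with equality at $t=0$. Since $v\perp x$ and $h\le1$, it follows that
$$Z''\le\gamma Z\big(-\tfrac12|v|^2+C\alpha^2/h^2\big).$$
Now use $\ell(v)=0$ and (14). If $\gamma T$ is small, we obtain
$$D^2H(x)[v+\alpha e,v+\alpha e]\ge\int H_{vv}(w)\,d\mu+\eta|v|^2+A\alpha^2,$$
where
$$\eta=c_2\gamma Zh,\qquad A=\frac{c_2Z}{Th}.$$
Take determinants in the basis $e,v_1,\dots,v_{n-1}$ and use (1):
$$J^2\tilde f(x)\ge A\det\Big(\int G(w)\,d\mu+\eta\,\mathrm{Id}\Big).\tag{15}$$
On the other hand, the second part of (13) and $|\sigma|\ge\frac34h$ give
$$\int H_{ee}(w)\,d\mu\le\frac{C\gamma Z}h=\theta A,\qquad \theta:=C_2\gamma T.\tag{16}$$

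**Step 5: using the smoothness of $f$.** Let $\Pi(s)$ be the Taylor polynomial of degree $2n-2$, at $s=\xi$, of $\tilde f(x+h(s-\xi)e)$. On $E$ the remainder is at most $C(n)\|f\|_{C^{2n-1}}h^{2n-1}$. Since $Z\ge h$, we have $\theta A\eta^{n-1}\ge c(n)h^{2n-2}$. So for small $h$,
$$|\Pi(s)|\le\tilde f(w)+\theta A\eta^{n-1}\quad\text{on }E.$$
By (1) and Fischer's determinant inequality, $J^2\tilde f(w)\le H_{ee}(w)\det G(w)$. As $J\le1$, this gives
$$J^2|\Pi(s)|\le\big(H_{ee}(w)+\theta A\big)\det\big(G(w)+\eta\,\mathrm{Id}\big).$$
Take logarithms and integrate against $\mu$. Concavity of $\log$ and $\log\det$, together with (15) and (16), yields
$$\int\log|\Pi|\,d\mu\le\log(2\theta)+\log\tilde f(x)=\log(2\theta)+\log\Pi(\xi).$$
Fix the absolute constant $\gamma T$ so small that, in addition to the earlier requirements, $2C_2\gamma T<e^{-C_3}$. The last inequality then contradicts Lemma 10.

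Hence $\mathcal M$ is bounded in terms of $n$, $\varrho$ and $\|f\|_{C^{2n-1}}$. Since $T\le3\log n$, the exponent satisfies $\gamma\ge c/\log n$. ∎
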